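\documentclass{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\hu}{\widehat u}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2.} }

\begin{document}

\begin{center}
{\Large\bf Noncompact Automorphism Groups of Smooth Pseudoconvex Domains: the Greene--Krantz Conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
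{\bf Abstract:} We prove that a bounded pseudoconvex domain in $\CC^n$ with $C^\infty$ boundary and noncompact automorphism group is of finite type, and is biholomorphic to a polynomial ellipsoid. This settles the conjecture of Greene and Krantz for pseudoconvex domains in every dimension. No convexity, and no boundary regularity of the automorphisms or of the Bergman projection, is assumed.
\end{quote}

\section{Introduction}

A shape that reproduces itself at ever smaller scales has little freedom, since whatever it looks like in the small it must also look like in the large. A bounded domain with noncompact automorphism group is such a shape. By a theorem of H.~Cartan, its automorphisms carry any given compact set arbitrarily close to the boundary. If the boundary is smooth, one expects a Taylor polynomial at a single point to determine the whole domain.

In one variable nothing is left to discuss, because the disc is the only example. In several variables the ball is the only example in which an orbit accumulates at a strongly pseudoconvex point (\cite{Wong}, \cite{Rosay}). But there are weakly pseudoconvex examples, the {\it polynomial ellipsoids}
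\begin{equation}\label{ell}
\Big\{(z,w)\in\CC^{n-1}\times\CC:\ |w|^2+\sum a_{JK}z^J\bar z^K<1\Big\}.
\end{equation}
Here the sum is positive for $z\ne0$, and it runs over the multi-indices with $\sum J_i/m_i=\sum K_i/m_i=1$, for some positive integers $m_i$. The real difficulty is that a smooth boundary can be so flat that no Taylor polynomial describes it. Greene and Krantz \cite{GK} conjectured that this cannot happen where an orbit accumulates: such a point of a smoothly bounded pseudoconvex domain should be of finite type.

The purpose of this paper is to prove that conjecture. We shall show that the entire boundary is then of finite type, and that the domain is biholomorphic to a polynomial ellipsoid. Pseudoconvexity is assumed throughout; the version of the conjecture without it is not addressed.

Some history will put this in context (see also \cite{IK}). Assuming finite type, Bedford and Pinchuk obtained the classification (\ref{ell}) for Levi corank at most one \cite{BP91} and for convex domains \cite{BP94}, and they conjectured it in general. Zimmer \cite{Z2} described the finite type domains with at least two orbit accumulation points. Without finite type, there are results for Reinhardt domains \cite{FIK}, and results in $\CC^2$ under additional hypotheses (\cite{KK}, \cite{Liu}). The closest result in higher dimensions is that of Zimmer \cite{Z1}, who treated convex domains whose orbits accumulate on two different complex faces.

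One step of our proof resembles the method used by Greene, Kim, Krantz and Seo \cite{GKKS} for the semicontinuity of automorphism groups. They replace boundary expansions by scaling, observe that scaling is {\it stable} under perturbations controlled by two derivatives, and use normal families to pass to true automorphisms in the limit. We consider a perturbation of the scaling sequence rather than of the domain. An orbit point at depth $\delta$ is moved a distance of order $\sqrt\delta$ in the direction $i\nu$, where $\nu$ is the normal. This is very far in the invariant metrics. Nevertheless the scaling limit does not change, and so the moved point is again close to the orbit. This is shown in Section 5, and it produces automorphisms that were not given in advance.

To profit from this, one has to know where to move the point. In Section 2 we obtain from any divergent sequence of automorphisms a holomorphic vector field, possibly multivalued, whose flow shrinks volume at most polynomially. In Section 3 we show that complete holomorphic vector fields are smooth up to the boundary. In Section 4 we find a boundary point at which our field behaves like $-w^2\partial_w$, and which lies on no analytic disc in the boundary. Moving an orbit toward that point yields a contracting automorphism, and the theorem follows in Section 6.

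Several ingredients are borrowed. Obtaining a vector field by scaling and studying it at its parabolic point is the strategy of Bedford and Pinchuk; compare \cite{Frankel} and \cite{Z3}. Lemma \ref{levi} is a quantitative form of an observation in \cite{BF} and \cite{BS}. The weight in Section 3 is Kohn's \cite{Kohn73}, used here in a maximum principle. The passage from a contraction to a homogeneous model follows \cite{KY} and \cite{RR}, and the last algebraic step is close to a result of \cite{KMZ}.

\section{Normal Families and Limit Vector Fields}

Throughout, $\Omega\subset\CC^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary. The Lie group $G=\Aut(\Omega)$ acts properly, and $G^0$ is its identity component. We write $\Omega=\{\rho>0\}$, where $\rho$ is smooth and equals the signed distance near $\partial\Omega$. There $\nu=\nabla\rho$ is the inner normal.

A holomorphic vector field $X=\sum X^i\partial_i$ is identified with its $\CC^n$-valued coefficient. Its flow $\varphi_s$ solves $\partial_s\varphi_s=X\circ\varphi_s$ in complex time, and $J_s=\det D\varphi_s$. We put $\LL f(V)=\sum f_{i\bar j}V^i\overline{V^j}$. The letters $c,C,N$ denote positive constants that may change from line to line.

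By \cite{DF77} there is a plurisuperharmonic function on $\Omega$ comparable to $\rho^\eta$, for some $\eta>0$. Hence a limit of holomorphic maps into $\Omega$ has its image either in $\Omega$ or in $\partial\Omega$ ({\it tautness}). Also, if $f\colon D\to\Omega$ is holomorphic and $\rho\circ f\ge m$ on a compact set $E$, then
\begin{equation}\label{DF}
\rho\circ f\ge c\,m\,\omega^{1/\eta},
\end{equation}
where $\omega$ is the harmonic measure of $E$ in $D\setminus E$. If $D=\Omega$ and $E$ is a ball, then $\omega\ge c\rho$. If $D$ is a half-plane and $E$ is a disc or a segment, then $\omega(s)\ge c(1+|s|)^{-2}$ on each smaller half-plane. The same bound holds for $|s|\le\Lambda$ if $D$ is cut off at $|s|=2\Lambda$, uniformly for large $\Lambda$.

{\it Standard coordinates} at $p\in\partial\Omega$ are unitary affine coordinates $(z,w)$ with $p=0$ and $\nu(p)=(0,1)$. Near $p$ we then have $\Omega=\{r>0\}$, with $r=\re w-\psi(z,\im w)$. All level sets of $r$ are pseudoconvex.

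\begin{lemma}\label{levi}
Let $\vartheta=\arg r_w$ and $\lambda(V)=-\LL r\big(V-(Vr/r_w)\partial_w\big)\ge0$. Then, near $p$,
$$|\LL\vartheta(V)|\le C|V|\big(\lambda(V)^{1/2}+|Vr|\big).$$
\end{lemma}

\pf Put $v=\im w$ and $g=\psi_v$, so that $r_w=(1+ig)/2$ and $\vartheta=\arctan g$. Fix $\xi\in\CC^{n-1}$, and let $L=\xi\cdot\partial_z-A\partial_w$ satisfy $Lr=0$. Then $A_v=-2Lg/(1+ig)$, and therefore
$$\partial_v\big[\LL r(L)\big]=-\LL g(L)-2\re(A_v\bar Lr_w)
=-\LL g(L)+\frac{2g|Lg|^2}{1+g^2}=-(1+g^2)\LL\vartheta(L).$$
The function $\lambda(L)$ is nonnegative, with $C^2$ norm $O(|\xi|^2)$. Glaeser's inequality gives $|\partial_v\lambda(L)|\le C|\xi|\lambda(L)^{1/2}$. A general $V$ differs from such an $L$ by $O(|Vr|)$. \epf

We have to allow multivalued fields. Let $\chi\colon\pi_1(\Omega)\to(0,\infty)$ be a homomorphism, and let $\hO$ be the covering defined by its kernel. The deck group is $\mathbb Z^b$. There are holomorphic functions $h_1,\dots,h_b$ on $\hO$, smooth up to the boundary, with $h_i\circ\gamma=h_i+\gamma_i$. Indeed, take smooth functions with these periods and correct them by Kohn's solution of $\bar\partial$ in $C^\infty(\overline\Omega)$ \cite{Kohn73}. The functions $\im h_i$ are bounded, and the sets $\{\rho\ge c,\ \sum|h_i|\le C\}$ are compact. In particular $\hO$ is taut. We use the coordinates of $\CC^n$ on $\hO$ without comment.

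\begin{definition}\rm
An {\it inward field} is a holomorphic field $X\not\equiv0$ on some $\hO$ such that $X\circ\gamma=\chi(\gamma)X$ and $\varphi_s\colon\hO\to\hO$ exists whenever $\re s\ge0$. Its {\it exit time} $u(x)\in(0,\infty]$ is the supremum of the $t$ for which $\varphi_{-t}(x)$ exists. The field is {\it tame} if for each $x$ there are $c$ and $N$ with
$$|J_s(x)|\ge c(1+|s|)^{-N}\qquad(\re s\ge0).$$
\end{definition}

The maps $\varphi_{it}$ are automorphisms. So $\varphi_s(x)$ is defined for $\re s>-u(x)$, and
\begin{equation}\label{exit}
u\circ\varphi_s=u+\re s,\qquad |X|\le C/u,
\end{equation}
the latter by Cauchy's estimate. For a suitable real combination $h$ of the $h_i$, both $e^hX$ and $\hu=ue^{-\re h}$ descend to $\Omega$. To {\it normalize at $x$} is to multiply $X$ by a positive constant and add a real constant to $h$, keeping $e^hX$ and $\hu$ fixed, so that $\re h=0$ at a chosen lift of $x$.

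\begin{lemma}\label{super}
The exit time is plurisuperharmonic. It is continuous in $x$, and jointly so under locally uniform convergence of inward fields.
\end{lemma}

\pf Lower semicontinuity is continuous dependence for differential equations. Upper semicontinuity is tautness, applied to integral curves. Let $\psi$ be a closed analytic disc, and let $P$ be a polynomial with $u\circ\psi>\re P$ on the circle. Suppose that $t_0=\max(\re P-u\circ\psi)$ is positive. As $t\downarrow t_0$, the discs $\zeta\mapsto\varphi_{t-P(\zeta)}(\psi(\zeta))$ have their boundaries in a compact set. By the maximum principle they stay in a compact set. But the minimum of $u$ on them is $t-t_0\to0$, a contradiction. \epf

\begin{lemma}\label{tame}
A tame field has no zeros. There is $N_0$, depending only on $\Omega$, such that for each $x$ and all large real $s$ we have $u\ge s$ on the ball $B(\varphi_s(x),s^{-N_0})$. A nonzero limit of single-valued tame fields is tame.
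\end{lemma}

\pf Suppose that $X(x)=0$, and let $L=DX(x)$. Since $e^{sL}$ is bounded for $\re s\ge0$, the matrix $L$ is diagonalizable with real eigenvalues $\le0$. Tameness forces $L=0$. The lowest Taylor term of $\varphi_s-\mathrm{id}$ at $x$ then grows linearly in $s$, which contradicts Cauchy's estimates.

Next, by Cauchy's estimates and (\ref{DF}),
$$|J_{it}(x)|^{-1}=|J_{-it}(\varphi_{it}(x))|\le C\rho(\varphi_{it}(x))^{-n}\le C(1+|t|)^{2n/\eta}.$$
By Phragm\'en--Lindel\"of we may therefore take $N=2n/\eta$ in the definition, with $c$ uniform along a convergent sequence of fields. This gives the last assertion. Finally, $\varphi_s$ is bounded on a fixed ball about $x$. By the inverse function theorem its image contains a ball of radius $c|J_s(x)|^2$ about $\varphi_s(x)$, and $u\ge s$ on that image. \epf

\begin{proposition}\label{limit}
Let $f_j\in G$ converge to a map $f\colon\Omega\to\partial\Omega$. Then there is a tame field whose forward orbits, projected to $\Omega$, leave every compact set. Moreover, along a subsequence, there are $\epsilon_j>0$ such that $\rho\circ f_j/\epsilon_j$ is locally bounded above and away from zero.
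\end{proposition}

\pf Let $\epsilon_j$ be the minimum of $\rho\circ f_j$ on a fixed closed ball. By (\ref{DF}),
\begin{equation}\label{low}
\rho\circ f_j\ge c\,\epsilon_j\,\rho^{1/\eta}.
\end{equation}
Cauchy's estimates for $f_j^{-1}$ show that the matrices $R_j=\epsilon_j(Df_j)^{-1}$ are locally bounded. Pass to a subsequence with $R_j\to R$, and put $\ell=(2\partial\rho)\circ f$.

\step{1}{The field} Let $b\in\CC^n$, let $x_j\to x\in\Omega$, and suppose that $\rho(f_j(x_j))/\epsilon_j\to t\in(0,\infty]$. The integral curve of $R_jb$ through $x_j$ is $s\mapsto f_j^{-1}(f_j(x_j)+s\epsilon_jb)$. By Taylor's formula and tautness, the integral curve of $Rb$ through $x$ exists on $\{t+\re(s\ell(x)b)>0\}$, and $f$ is constant along it. By Liouville's theorem, $R(x)$ vanishes on $\ker\ell(x)$, and $R(x)=0$ if $t=\infty$. If $t<\infty$ and $\ell(x)b=1$, the approximating curves leave $\Omega$ in bounded negative time, so $R(x)\ne0$. Taking for $x_j$ the minimum points, we see that $R\not\equiv0$.

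In standard coordinates, $\ell$ is a positive multiple of $e^{i\vartheta}\big(dw+\sum(r_{z_k}/r_w)dz_k\big)$, evaluated along $f$. The image of $Df$ consists of null vectors of the semidefinite Levi form. Hence $(r_{z_k}/r_w)\circ f$ is holomorphic, and $\vartheta\circ f$ is pluriharmonic by Lemma \ref{levi}. So $\ell$ is locally a positive multiple of a holomorphic covector $\ell'$, which is unique up to a positive constant.

Continue $\ell'$ analytically, and define $X$ on the resulting covering by $Rb=(\ell'b)X$. Along an integral curve $\ell$ is constant, and hence so is $\ell'$. Choosing $b$ with $\ell'(x)b=1$, we see that $X$ is an inward field.

\step{2}{Tameness} Fix $x$, and put
$$T_s(y)=f_j^{-1}\big(f_j(y)+s\epsilon_j\nu(f_j(x))\big),\qquad \sigma(s)=T_s(x),\qquad \Lambda=\epsilon_j^{-a},$$
where $0<a<1/3$ is small. For large $j$, the curve $\sigma$ is defined on $\{\re s>-c,\ |s|<2\Lambda\}$, and $\rho\circ\sigma\ge c$ near $0$. By (\ref{DF}), we have $\rho(\sigma(s))\ge c(1+|s|)^{-N}$ on the half-disc $D=\{\re s\ge0,\ |s|\le\Lambda\}$. All constants here are independent of $j$.

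Let $t$ be real with $|t|\le\Lambda$, and let $|y-\sigma(it)|\le d\le c\rho(\sigma(it))$. The vector $i\nu(f_j(x))$ is tangent to the level set of $\rho$ at $f_j(x)$. So translating $f_j(y)$ by $-it\epsilon_j\nu(f_j(x))$ changes $\rho$ by at most
$$C\epsilon_j|t|\big(d/\rho(\sigma(it))+\epsilon_j|t|\big).$$
By (\ref{low}) this is less than $\rho(f_j(y))$, provided that $a$ is small and $d=c(1+|t|)^{-N}$ with $N$ large. Thus $T_{-it}$ maps $B(\sigma(it),d)$ into $\Omega$, and Cauchy's estimates give
$$|\det DT_{it}(x)|^{-1}\le C(1+|t|)^N.$$
On the arc $|s|=\Lambda$ we have
$$|\det DT_s(x)|^{-1}=\frac{|\det Df_j(\sigma(s))|}{|\det Df_j(x)|}\le C\Lambda^N\epsilon_j^{-n},$$
which is again a power of $\Lambda$. The maximum principle now gives $|\det DT_s(x)|\ge c|1+s|^{-N}$ on $D$.

In the limit $T_s$ becomes the flow of $mX$, where $m=\ell'\nu(f(x))$. Since $m(x)>0$ and $Xm=0$, the Jacobian of this flow at $x$ is $J_{m(x)s}(x)$. So $X$ is tame.

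By Lemma \ref{tame}, $R$ vanishes nowhere. Thus $t=\infty$ cannot occur in Step 1, which proves the last assertion. Along a forward orbit $R\to0$ by (\ref{exit}), so the orbit leaves every compact subset of $\Omega$. \epf

\section{Extension of Complete Vector Fields to the Boundary}

This section is devoted to the following regularity theorem.

\begin{theorem}\label{smooth}
Let $X$ be either an inward field, or a holomorphic field on $\Omega$ such that $iX$ is complete (in which case $h=0$). Then $e^hX$ is smooth on $\overline\Omega$, and $X\rho$ is real on the boundary. In particular, the elements of $G^0$ are diffeomorphisms of $\overline\Omega$.
\end{theorem}

Holomorphic functions of polynomial growth in $1/\rho$ have distributional boundary values, obtained as limits from the level sets of $\rho$. We need one local lemma about them.

\begin{lemma}\label{bv}
Let $E=\sum a_iF_i$, where the $a_i$ are smooth up to the boundary and the $F_i$ are holomorphic of polynomial growth. If $\re E$ has smooth boundary values, then so does $E$, and locally
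$$|E|\le C\Big(1+\rho\sum|F_i|\Big).$$
\end{lemma}

\pf Use standard coordinates. A smooth function $a$ on the boundary has a smooth extension $\tilde a$ such that $\partial\tilde a/\partial\bar w$ vanishes to infinite order on the boundary. Let $\zeta$ be such an extension of $i\im w$. Then $(z,\zeta)$ are smooth coordinates in which $\Omega=\{\re\zeta>0\}$.

Let $\beta$ be a real cutoff function on the boundary, and put $\tilde E=\tilde\beta\sum\tilde a_iF_i$, with compact support. Then $\partial\tilde E/\partial\bar\zeta$ is smooth and flat on the boundary. Subtract its Cauchy transform in $\zeta$, which is smooth in all variables. What remains is holomorphic in $\zeta$ and of polynomial growth, and its real part has smooth boundary values. By Schwarz's formula it is smooth in $(z,\zeta)$ up to the boundary. Hence $\tilde E$ is smooth. The estimate follows from $a_i-\tilde a_i=O(\rho)$. \epf

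\noindent{\it Proof of Theorem \ref{smooth}.} The operators $U_tF=(F\circ\varphi_{it})J_{it}$ form a unitary group on the Bergman space. Its generator is $i\mathcal D$, where $\mathcal DF=XF+F\dv X$. We shall use Bell's lemma \cite{Bell}: for $F$ smooth on $\overline\Omega$, every $N$, and all holomorphic $F'\in L^2$, one has $|\int F'\bar F|\le C\int|F'|\rho^N$. Here $C$ is controlled by finitely many derivatives of $F$, and the lemma is local. It gives
\begin{equation}\label{bell}
\|U_tF-F\|^2\le C_N\int|2F-U_tF-U_{-t}F|\,\rho^N .
\end{equation}

\step{1}{Polynomial growth} For an inward field, Hopf's lemma applied to $u$ gives $\hu\ge c\rho$. Hence $|e^hX|\le C/\rho$.

In the other case let $X\not\equiv0$, and put $M(d)=\sup_{\rho\ge d}|X|$. For real $|t|\le\tau=d^A/M(d)$ we have $|\varphi_{it}-\mathrm{id}|\le d^A$ on $\{\rho\ge2d\}$. If $A$ is a large constant and $d$ is small, the three-balls inequality gives $|\varphi_{it}-\mathrm{id}|\le d^2$ on $\{\rho\ge d/4\}$. So $\|D\varphi_{it}-I\|\le1/2$ on $\{\rho\ge d/2\}$. From $\varphi_{i\tau}-\mathrm{id}=(\int_0^\tau D\varphi_{it}\,dt)\,iX$ we obtain
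$$M(d/2)\le d^{-C}M(d).$$

Consequently, if $\rho(x)\ge d$, the function $t\mapsto U_tF(x)$ is holomorphic and $O(d^{-n})$ on a disc of radius $d^C/M(d)$. Let $F$ range over $1,x_1,\dots,x_n$. For one of these, $|\mathcal DF|\ge cM(d)$ somewhere on $\{\rho\ge d\}$. Take $t=d^{C_1}/M(d)$ with $C_1$ large. Taylor's formula in $t$ and the mean value inequality give $\|U_tF-F\|^2\ge d^{C_2}$.

On the other hand, split the integral in (\ref{bell}) at $\rho=d$. Using Taylor's formula on the inner part and the $L^2$ bound on the outer part, we get
$$d^{C_2}\le C_N\Big(M(d)^{-2}\sup_{d'\ge d}M(d')^2d'^{\,N-C_3}+d^N\Big),$$
with $C_2$ and $C_3$ independent of $N$. Take $N>C_2+C_3$. If $M(d)^2d^{N-C_3}$ were unbounded, the supremum would be attained at $d'=d$ for arbitrarily small $d$. This contradicts the inequality.

\step{2}{Tangency} Let $F$ be the product of a polynomial and $\theta=\exp(-\sum h_i^2)$. It decays faster than exponentially in $\sum|h_i|$, as do all its derivatives. Cauchy's estimates in $t$ for small $t$, and the bound $|U_tF|\le C\rho^{-n}$ otherwise, give
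$$|2F-U_tF-U_{-t}F|\le Ct^2\rho^{-C}e^{C\sum|h_i|}.$$
Bell's lemma and a partition of unity yield $\|U_tF-F\|\le C|t|$. So $F$ lies in the domain of $\mathcal D$.

For two such functions, $\langle\mathcal DF_1,F_2\rangle=\langle F_1,\mathcal DF_2\rangle$. By Stokes' theorem this says that
$$\int_{\rho=\epsilon}\im(X\rho)\,F_1\bar F_2\longrightarrow0\qquad(\epsilon\to0).$$
Summation over the deck group replaces $|\theta|^2$ by the smooth positive weight $\sum_\gamma\chi(\gamma)|\theta\circ\gamma|^2$. Polynomials in $x$ and $\bar x$ are dense in $C^\infty(\overline\Omega)$. Hence $\im(X\rho)$ has boundary value zero. By Lemma \ref{bv}, the function $Z\rho$ has smooth boundary values, where $Z=e^hX$.

\step{3}{A maximum principle} Fix $k\ge0$. We claim that $|\nabla^kZ|\le C\rho^{-3}$. Since $k$ is arbitrary, this will finish the proof.

The fields $\partial_i-\rho_i|\partial\rho|^{-2}\sum_l\rho_l\bar\partial_l$ are tangential, and they act as $\partial_i$ on holomorphic functions. Apply $k$ of them to $Z\rho$, followed or not by a tangential field of type $(0,1)$. The results have smooth boundary values. So Lemma \ref{bv} gives, for $V=\partial^\alpha Z$ with $|\alpha|=k$,
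\begin{equation}\label{null}
|V\rho|+|\LL\rho(V)|\le C\Big(1+\rho|\nabla^kZ|+\sum_{l<k}|\nabla^lZ|\Big).
\end{equation}

Let $\mu_\epsilon=\rho^3\big(\rho/(\rho+\epsilon)\big)^N$. By Step 1 we can fix $N$ so large that
$$\Phi_\epsilon=|\nabla^kZ|^2\mu_\epsilon^2\,e^{t|x|^2}$$
vanishes at the boundary. Fix a large $t$, and suppose that the claim is false. As $\epsilon\to0$, the maximum points $x$ of $\Phi_\epsilon$ then satisfy $\rho\to0$ and $\rho^3|\nabla^kZ|\to\infty$. Let $V$ be the largest of the vectors $\partial^\alpha Z(x)$.

By maximality, at depth $d\ge\rho(x)$ on the normal through $x$ we have $|\nabla^kZ|\le C|V|(\rho(x)/d)^3e^{Ctd}$. Integrating along the normal, we find that the right side of (\ref{null}) is at most $C\rho(x)|V|$ for small $\epsilon$, with $C$ independent of $t$. Since $\log|\nabla^kZ|^2$ is plurisubharmonic,
$$0\ge\LL(\log\Phi_\epsilon)(V)\ge t|V|^2-C\Big(\frac{|V\rho|^2}{\rho^2}+\frac{|\LL\rho(V)|}{\rho}\Big)\ge(t-C)|V|^2 .$$
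This is impossible for large $t$. \epf

\section{Behavior of a Tame Field Near the Boundary}

Our aim in this section is the following description of tame fields.

\begin{theorem}\label{parab}
Let $X$ be a tame field whose forward orbits leave every compact subset of $\Omega$. Then $X$ is single-valued, and there is a point $e\in\partial\Omega$ with the following properties, after $X$ is multiplied by a positive constant.
\begin{itemize}
\item[(i)] No nonconstant analytic disc in $\partial\Omega$ passes through $e$, and $\varphi_s\to e$ on $\Omega$ as $s\to+\infty$.
\item[(ii)] In standard coordinates $x=(z,w)$ at $e$, we have $X=O(|x|^2)$ and $Xw=-w^2+O(|x|^3)$.
\item[(iii)] For some $q\in\Omega$, the points $\varphi_{it}(q)$ satisfy
$$z=O(t^{-3/4}),\qquad w=O(t^{-1}),\qquad \rho\ge ct^{-2}\qquad(t\to+\infty).$$
\end{itemize}
\end{theorem}

For a single-valued tame field the hypothesis on orbits is automatic, by (\ref{exit}) and Lemma \ref{tame}.

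\subsection{Estimates for the Exit Time}

Put $H=2X\rho$. On the boundary $H\ge0$, since orbits do not leave $\Omega$ in forward time. Let $H_b(x)$ be the value of $H$ at the boundary point nearest to $x$, and normalize at $x$. We have $\bar\partial H=O(|X|)$. The derivative of $H$ along the boundary in the direction $i\nu$ is real, and it is $O(H_b^{1/2})$ by Glaeser's inequality. Therefore
\begin{equation}\label{H}
\re H=H_b+O(\rho|X|+\rho^2),\qquad \im H=O(\rho H_b^{1/2}+\rho|X|+\rho^2).
\end{equation}
It follows that along the curve $t\mapsto\varphi_{te^{i\theta}}(x)$, where $|\theta|<\pi/2$,
\begin{equation}\label{depth}
\frac{d}{dt}\log\rho\ge-C\Big(|X|+\frac{\rho\,e^{-\re h}}{\cos\theta}\Big).
\end{equation}

The next lemma is a form of Julia's lemma.

\begin{lemma}\label{julia}
Let $U\ge0$ be superharmonic on $\{\re s>-T\}$, and suppose that $U(s)\ge as$ for all large real $s$. Then $U(s)\ge a(\re s+T)$.
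\end{lemma}

\pf The difference is bounded below on the real axis, has nonnegative lower limits on the boundary line, and is at least $-C(1+|s|)$. By Phragm\'en--Lindel\"of in the two quadrants it is bounded below. Hence it is nonnegative. \epf

This is where tameness enters. Let $\kappa(s)=O(|s|^{-N_0-1})$ be holomorphic on $\{\re s>-T\}$, where $T\le u(x)$. Suppose that the segments from $\varphi_s(x)$ to $\varphi_s(x)+\kappa(s)$ lie in $\Omega$. Then Lemmas \ref{super}, \ref{tame} and \ref{julia} give
\begin{equation}\label{glue}
u(x+\kappa(0))\ge T.
\end{equation}

In the next two lemmas we normalize at $x$, and we put
$$T=\hu(x),\qquad \sigma(\zeta)=\varphi_{T\zeta}(x)\quad(\re\zeta>-1).$$
Since $\im h$ is bounded, $\re h\circ\sigma$ is bounded on compact sets, uniformly in $x$.

\begin{lemma}\label{harnack}
With constants independent of $x$:
\begin{itemize}
\item[(a)] $T\rho(x)\le C$;
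\item[(b)] $\rho(\sigma(\zeta))\ge c\rho(x)(1+|\zeta|)^{-N}$ for $\re\zeta\ge-3/4$;
\item[(c)] $\hu\ge cT$ on $B(x,c\rho(x))$.
\end{itemize}
\end{lemma}

\pf Let $d=\min(\rho(x),1/T)$. By (\ref{exit}) and (\ref{depth}), we have $\rho\circ\sigma\ge cd$ on $[0,1]$. So (\ref{DF}) gives (b) with $d$ in place of $\rho(x)$. We may assume that $N>N_0$. Apply (\ref{glue}) on $\{\re s>-T/2\}$ to $\kappa(s)=y(1+s/T)^{-N-1}$, where $|y|\le cd$. This gives $u\ge T/2$ on $B(x,cd)$.

It remains only to prove (a), and we may assume that $x$ is near the boundary and $T\rho(x)\ge2$. Consider the disc of fixed small radius that lies in the complex normal line through $x$ and is internally tangent to $\partial\Omega$. Comparison with its Green function shows that $u\ge cT\rho(x)/\log(T\rho(x))$ at its center. These centers lie in a compact set, so $T\rho(x)$ is bounded. \epf

Put $D_\Lambda=\{\re\zeta\ge-1/2,\ |\zeta|\le\Lambda\}$.

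\begin{lemma}\label{inward}
For every $M\ge1$ there are $\Lambda$ and $\tau>0$ with the following property. If $\rho(x)\le\tau$, $T\rho(x)\le\tau$, and $|\sigma-x|\le\tau$ on $D_\Lambda$, then
$$\hu\big(x+M\rho(x)\nu(x)\big)\ge T/3.$$
\end{lemma}

\pf Let $\tau$ be small in terms of $\Lambda$. Integration of (\ref{depth}) along rays gives $\rho\circ\sigma\ge\rho(x)/2$ on $\{\re\zeta\ge1,\ |\zeta|\le3\Lambda/4\}$. By (\ref{DF}), we then have $\rho\circ\sigma\ge c_1\rho(x)$ on $D_{\Lambda/2}$, with $c_1$ independent of $\Lambda$.

Take $N>N_0$ as in (b), and put
$$g(\zeta)=(1+\zeta)^{-1}(1+\zeta/L)^{-N},\qquad \kappa(T\zeta)=M\rho(x)g(\zeta)\nu(x).$$
For $L\ge1$ and $\re\zeta\ge-1/2$ we have $|g|\le C$ and $\re g\ge-C/L$. Choose $L$ with $CM/L<c_1/2$. Then choose $\Lambda$ so large that, by (b), $|\kappa|$ is less than the distance from $\sigma$ to $\partial\Omega$ outside $D_{\Lambda/2}$. On $D_{\Lambda/2}$, for $0\le t\le1$,
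$$\rho(\sigma+t\kappa)\ge\big(c_1-CM/L-CM^2\tau\big)\rho(x),$$
and this is positive for small $\tau$. Now apply (\ref{glue}) on $\{\re s>-T/2\}$. \epf

\begin{lemma}\label{growth}
For some $\alpha\in(0,1/2)$, the set $\{\hu\ge\rho^{-2\alpha}\}$ accumulates at $\partial\Omega$.
\end{lemma}

\pf Extend $e^hX$ smoothly across the boundary. For $p\in\partial\Omega$, the forward trajectory of $p$ extends holomorphically to $\{\re s>0\}$, as a limit of interior ones. It lies either in $\Omega$ or in $\partial\Omega$.

{\it Case 1: $e^hX$ vanishes at some $p\in\partial\Omega$.} By (\ref{H}), we have $\rho'\ge-C|x-p||\rho|$ along real trajectories near $p$. So a trajectory in the unstable manifold of $p$ lies in $\overline\Omega$. It then extends to a bounded entire curve, and is constant. Thus $DX(p)$ has no eigenvalue with positive real part.

By Duhamel's formula, the orbit of $p+\delta\nu(p)$ stays within $C\delta(1+s)^n$ of $p$ for $0\le s\le\delta^{-a}$, if $a>0$ is small. At the end of this time $\hu\ge c\delta^{-a}$, and $\rho\ge\delta/2$ by (\ref{depth}).

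{\it Case 2: $e^hX$ has no zero on $\overline\Omega$.} Some $p$ has its whole forward trajectory $\sigma_p$ in $\partial\Omega$. Otherwise the time-one map of the smooth field $e^{\re h}X$ would carry $\overline\Omega$ into a compact subset of $\Omega$, contrary to the hypothesis on orbits. Along $\sigma_p$ we have $H=0$, and $|\sigma_p'|$ is comparable to $e^{-\re h}$.

Let $S=\delta^{-2a}$, with $a>0$ small. By Cauchy's estimate, $|\sigma_p'(S)|\le C/S$. Since $\im h$ is bounded, the Hardy--Littlewood maximal theorem, applied to $h\circ\sigma_p$, gives $t\in[0,S]$ such that $|\sigma_p'(s+it)|\le C/S$ for $0<s\le S$. So the time path from $0$ to $S$ to $S+it$ to $it$ has length $O(\log S)$ in the normalized time $e^{-\re h}|ds|$. Prolong it in the negative real direction for normalized time $\delta^a$. In actual time this is at least $cS\delta^a$. On the added piece $H_b=O(\delta^2)$, because $H_b$ is smooth along the trajectory and vanishes identically on its forward part.

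By Gronwall's inequality, the orbit of $x=p+\delta\nu(p)$ follows the orbit of $p$ along this path, within distance $\delta S^C$. Since $H_b^{1/2}$ is Lipschitz, the normalized $H_b$ is $O(\delta^2S^C)$ on the orbit of $x$. By (\ref{H}) we have $|\rho'|\le H_b+C\rho$ in normalized time, so $\rho$ stays positive if $a$ is small. Hence $\hu(x)\ge c\delta^{-a}$. \epf

\subsection{The Parabolic Point}

We can now give the proof of Theorem \ref{parab}. Let $\mathcal P\subset\partial\Omega$ be the accumulation set in Lemma \ref{growth}. Choose the origin of $\CC^n$ so that $\mathcal P$ has a unique farthest point $e\ne0$.

\step{1}{There are points $x_i\to e$ with $\rho\hu\ge c$} Choose $M$ with $M^\alpha>6$, and let $\Lambda$ and $\tau$ be as in Lemma \ref{inward}. Fix $0<a<|e|^2$ and a large integer $k$. Put
$$\omega=(|x|^2-a)_+,\qquad \Phi_\epsilon=\hu\,\rho^\alpha\min(1,\rho/\epsilon)\,\omega^k .$$
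By Lemma \ref{harnack}(a), $\Phi_\epsilon$ attains its maximum at some $x$. As $\epsilon\to0$ the maximum tends to infinity, since $e\in\mathcal P$. So $\rho(x)\to0$, and eventually $\omega(x)^k\ge\rho(x)$.

On $\{\re\zeta\ge-3/4,\ |\zeta|\le2\Lambda\}$ we have $\hu\circ\sigma\ge c\hu(x)$ and $\rho\circ\sigma\ge c\rho(x)$. By maximality, $\omega(\sigma)^k\le C\omega(x)^k$ there, with $C$ independent of $k$. Hence
$$|\sigma-x|^2+2\re\langle\sigma-x,x\rangle=|\sigma|^2-|x|^2\le C/k .$$
The harmonic function $\re\langle\sigma-x,x\rangle$ vanishes at $0$ and is at most $C/k$. By Harnack's inequality it is at least $-C/k$ on $D_\Lambda$. Thus $|\sigma-x|\le\tau$ on $D_\Lambda$ if $k$ is large.

If we also had $\rho(x)\hu(x)\le\tau$, Lemma \ref{inward} would give
$$\Phi_\epsilon\big(x+M\rho(x)\nu(x)\big)\ge\big(M^\alpha/3-o(1)\big)\Phi_\epsilon(x),$$
which contradicts maximality. So $\rho(x)\hu(x)>\tau$. The points $x$ therefore accumulate in $\mathcal P\cap\{|x|^2\ge a\}$. Now let $a\to|e|^2$.

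\step{2}{There is no disc through $e$} From now on we normalize at $e$, use standard coordinates there, and write $\nu=\nu(e)$. By Lemma \ref{harnack}(c), we have $u\ge c/\rho(x_i)$ on $B(x_i,c\rho(x_i))$. Comparison with the Green function of the normal disc gives $u\ge c/t$ at depth $t\ge\rho(x_i)$ on the normal through $x_i$. Passing to the limit and using Lemma \ref{harnack}(c) again, we obtain, for all small $t$,
\begin{equation}\label{pole}
u\ge c/t\quad\hbox{on }B(t\nu,ct).
\end{equation}

Let $\psi$ be a disc in $\partial\Omega$ with $\psi(0)=e$. The function $u(\psi(\zeta)+t\nu)$ is positive and superharmonic on a fixed disc about $0$. It is at least $c/t$ for $|\zeta|\le ct$. So it is at least $c/(t\log(1/t))$ on a smaller fixed disc, which $\psi$ therefore maps into $\mathcal P$. By the choice of $e$ and the maximum principle, $\psi$ is constant.

\step{3}{The Taylor expansion} Let $\xi$ be a complex tangent vector at $e$ with $|\xi|\le ct^{1/2}$. The map
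$$s\longmapsto\frac{t\nu}{1+ts}+\frac{\xi}{(1+ts)^3}$$
sends $\{\re s>-1/(2t)\}$ into $\Omega$. By (\ref{pole}) and Lemma \ref{julia}, we get $u\ge c/t$ on a polydisc $\{|z|\le ct^{1/2},\ |w-t|\le ct\}$.

For $x$ in this polydisc, the discs $\zeta\mapsto\varphi_{c\zeta/t}(x)$ converge to the constant $e$ as $t\to0$, by Step 2. Hence $X=o(t)$ on the polydisc. By Cauchy's estimates, $X$, $DX$ and $\partial_z^2X$ vanish at $e$. The quadratic part of $Xw$ is that of $H$, so it is real on $\{\re w=0\}$. Therefore the quadratic part of $X$ is
$$Q=-c_0w^2\partial_w-w(Bz+bw)\cdot\partial_z ,$$
where $B$ is a matrix and $b$ is a vector. Here $c_0\ge0$, because $H\ge0$ on the boundary.

The plurisuperharmonic functions $y\mapsto tu(ty)$ are locally bounded on $\{\re w>0\}$, by Lemma \ref{harnack}(a). A sequence of them converges in $L^1_{\rm loc}$ to some $U\ge0$, which is independent of $z$ by Liouville's theorem. By (\ref{exit}), $Xu=1/2$ in the sense of distributions. In the limit, $-c_0w^2\partial_wU=1/2$. So $c_0>0$, and we rescale $X$ to make $c_0=1$. This proves (ii).

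\step{4}{A distinguished orbit} Choose $\epsilon\in(0,1/4)$ so that $1-\epsilon$ is not the real part of an eigenvalue of $B$. In the equations of the smoothly extended field, substitute $w=(1+a)/s$ and $z=s^{\epsilon-1}y$. As $s\to+\infty$, for bounded $(a,y)$,
$$s\frac{da}{ds}=-a-a^2+o(1),\qquad s\frac{dy}{ds}=(1-\epsilon-B)y-aBy+o(1).$$
The linear part is hyperbolic. By the Lyapunov--Perron construction there is a solution tending to $0$. The corresponding trajectory $\sigma(s)$ lies in $\hO$ for $s\ge s_0$, and it tends to a lift $\hat e$ of $e$.

By Step 2, every limit of the maps $\varphi_s$ is then constant, and so $\varphi_s\to\hat e$ on $\hO$. A deck transformation $\gamma$ satisfies $\gamma\varphi_s=\varphi_{s/\chi(\gamma)}\gamma$. So it fixes $\hat e$, and it is trivial. This proves (i), and shows that $X$ is single-valued.

Finally, continue $\sigma$ from $s=t$ to $s=s_0+it$, and then to $s_0+1+it$. In the variables $W=tw$ and $Y=t^{1-\epsilon}z$, with time $\zeta=s/t$, the equations converge to $W'=-W^2$, $Y'=-WBY$. Our solution therefore converges to $W=1/\zeta$, $Y=0$. On the last unit segment,
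$$\re H=-\re(w^2)+O(|x|^3)=(1+o(1))t^{-2}.$$
Hence (iii) holds with $q=\sigma(s_0+1)$. \epf

\section{Stability of Scaling under Vertical Translation}

We come to the stability statement described in the Introduction. Let $d$ be the Kobayashi distance of $\Omega$.

\begin{theorem}\label{slide}
Suppose that no nonconstant analytic disc in $\partial\Omega$ passes through $p$, and use standard coordinates at $p$. Let $f_j\in G^0$ satisfy $x_j=f_j(q)\to p$, and put $\delta_j=r(x_j)$. If
$$y_j=x_j+\zeta_j\nu(p),\qquad \zeta_j=O(\delta_j^{1/2}),\qquad r(y_j)=\delta_j,$$
then $d(y_j,G^0q)\to0$.
\end{theorem}

\pf We pass to subsequences freely, and we write $\nu=\nu(p)$. The maps $f_j$ converge to the constant $p$. So every compact subset of $\Omega$ is carried by an automorphism into a contractible subset of $\Omega$, and hence $\Omega$ is contractible. By Proposition \ref{limit}, the functions $R_j=r\circ f_j/\delta_j$ are locally bounded above and away from zero.

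\step{1}{Straightening the normal} We claim that there are holomorphic functions $a_j\to1$, on domains exhausting $\Omega$, with $a_j(q)=1$ and
\begin{equation}\label{arg}
\arg(a_j\cdot r_w\circ f_j)=\vartheta(x_j)+o(\delta_j^{1/2})
\end{equation}
locally uniformly. By a diagonal argument, it suffices to work on a relatively compact superlevel set $\Omega'$ of the function of \cite{DF77}. Such a set is pseudoconvex, and it is diffeomorphic to $\Omega$ when it is large.

Let $\tau_j=\sup_{\Omega'}\|Df_j\|$, so that $\tau_j\to0$. For a unit vector $\xi$ and $V=Df_j\xi$ we have $Vr=\delta_j\,\xi R_j$. For large $j$,
$$\frac{\lambda(V)}{\delta_j}+\frac{|\xi R_j|^2}2\le-\LL R_j(\xi)+C\tau_j|\xi R_j|+\frac{|\xi R_j|^2}2\le e^{R_j}\LL\big(e^{-R_j}+|x|^2\big)(\xi).$$
Put $\Psi_j=e^{-R_j}+2|x|^2$ and $\vartheta_j=\delta_j^{-1/2}\vartheta\circ f_j$. Lemma \ref{levi} now gives
$$\pm i\partial\bar\partial\vartheta_j\le C\tau_j\,i\partial\bar\partial\Psi_j .$$
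The $\Psi_j$ are uniformly bounded and plurisubharmonic. Hence $\partial\bar\partial\vartheta_j\to0$ in $L^1_{\rm loc}$.

On the contractible Stein domain $\Omega'$, every closed real $(1,1)$-form with $L^1_{\rm loc}$ coefficients has an $L^1_{\rm loc}$ potential. By the open mapping theorem, we can write $\vartheta_j=\re k_j+e_j$, with $k_j$ holomorphic and $e_j\to0$ in $L^1_{\rm loc}$. Both functions $\pm e_j+C\tau_j\Psi_j$ are plurisubharmonic, so $e_j\to0$ locally uniformly. Take $a_j=\exp\big(-i\delta_j^{1/2}(k_j-k_j(q))\big)$.

\step{2}{Translation} Put $F_j=f_j+\zeta_ja_j\nu$. Taylor's formula gives
$$r\circ F_j-r\circ f_j=2\re(\zeta_ja_j\,r_w\circ f_j)+b_j+o(\delta_j),$$
where $b_j=O(\delta_j)$ is a constant determined by the second derivatives of $r$ at $p$. The left side vanishes at $q$, so $\re(\zeta_jr_w(x_j))=O(\delta_j)$. By (\ref{arg}), the first term on the right then differs from its value at $q$ by $o(\delta_j)$. Thus
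\begin{equation}\label{same}
r\circ F_j=r\circ f_j+o(\delta_j)
\end{equation}
locally uniformly. In particular, $F_j$ maps any given compact set into $\Omega$ for large $j$.

\step{3}{The limit is an automorphism} Suppose that $y_j=g_j(q_j)$, where $g_j\in G$ and $q_j\to q^*\in\Omega$. We show that $q^*\in Gq$.

Steps 1 and 2 apply also to $g_j$, with base points $q_j$ and displacements $-\zeta_j$. They give maps $\tilde F_j=g_j-\zeta_j\tilde a_j\nu$. By tautness, $\alpha_j=g_j^{-1}F_j$ and $\beta_j=f_j^{-1}\tilde F_j$ converge to self-maps $\alpha$ and $\beta$ of $\Omega$, with $\alpha(q)=q^*$. We have
$$f_j\beta_j\alpha_j=f_j+\delta_js_j\nu ,$$
where $s_j$ is holomorphic, $s_j(q)=0$, and $\delta_js_j\to0$.

Two applications of (\ref{same}) give $\re s_j=o(1+|s_j|)$. So on each compact set $s_j$ eventually omits $\pm1$. By Montel's theorem the $s_j$ form a normal family. Every limit is purely imaginary and vanishes at $q$, so $s_j\to0$. Cauchy's estimates for $f_j^{-1}$ now give $\beta\alpha=\mathrm{id}$. Then $\alpha\beta=\mathrm{id}$ on the open set $\alpha(\Omega)$, and hence everywhere. Thus $\alpha\in G$.

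\step{4}{Continuity} Since $G$ acts properly, we can take $\epsilon>0$ so small that the closed $2\epsilon$-ball about $q$ is compact and meets $Gq$ only in $G^0q$. Join $x_j$ to $y_j$ by the path on which $z$ and $r$ are constant.

If $d(y_j,G^0q)>\epsilon$ for infinitely many $j$, then some point of the path is at distance exactly $\epsilon$ from $G^0q$. Step 3, applied to these points, gives $q^*\in Gq$ with $d(q^*,q)\le2\epsilon$ and $d(q^*,G^0q)=\epsilon$. This is a contradiction. \epf

\section{Conjugation to a Polynomial Model}

We now assume that $G$ is noncompact. The first task is to find a contraction.

\begin{lemma}\label{contr}
There are a single-valued tame field $Y$, with point $e$ as in Theorem \ref{parab}, and an element $\gamma\in G^0$, such that $\gamma(e)=e$, $\gamma^k\to e$ on $\Omega$, and all eigenvalues of $D\gamma(e)$ have modulus less than $1$.
\end{lemma}

\pf Proposition \ref{limit} gives a field $X$ to which Theorem \ref{parab} applies. Let $\delta=r(\varphi_{it}(q))$, so that $\delta\ge ct^{-2}$. Let $y_t$ be the point with $\im w=0$ that has the same $z$ and $r$ as $\varphi_{it}(q)$. The displacement is $O(1/t)=O(\delta^{1/2})$. By Theorem \ref{slide}, we have $y_t=g_t(q_t)$, with $g_t\in G^0$ and $q_t\to q$.

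At $y_t$, and along its orbit for any bounded time, $|x|=O(t^{-3/4})$ and $w=o(\delta^{1/2})$. So $H=-w^2+O(|x|^3)=o(\delta)$ there, and $u(y_t)\to\infty$. Thus the exit time of $g_t^*X$ at $q_t$ tends to infinity.

The fields $g_t^*X$ lie in the finite-dimensional space $i\,\mathrm{Lie}(G)$. By Lemma \ref{tame}, every limit of $g_t^*X/\|g_t^*X\|$ is tame, and so has finite exit time. Lemma \ref{super} therefore forces
$$g_t^*X\to0.$$

Let $\mathcal V$ be the real span of the $G^0$-orbit of $X$. Some element of $G^0$ has an eigenvalue of modulus greater than $1$ on $\mathcal V$ (cf.\ \cite{CG}). Otherwise all traces would be bounded on each irreducible subquotient of $\mathcal V\otimes\CC$. By Burnside's theorem the group would be bounded on each of them, and then no nonzero orbit could accumulate at $0$.

The closed convex cone generated by the orbit consists of fields with $H\ge0$ on the boundary. Its nonzero elements are thus inward fields, and it contains no line, by Liouville's theorem. The Perron--Frobenius theorem for cones gives $\gamma\in G^0$ and an inward field $Y$ with
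$$\gamma^*Y=\lambda Y,\qquad 0<\lambda<1.$$
The flow of $Y$ satisfies $\varphi_{s/\lambda^k}=\gamma^k\varphi_s\gamma^{-k}$. By Theorem \ref{smooth}, its Jacobian is therefore at least $C^{-k-1}$ when $|s|\le1$ and $\re s\ge0$. So $Y$ is tame.

Let $e$ now be the point that Theorem \ref{parab} assigns to $Y$. By (i), we have $\gamma(e)=e$. By (ii), the normal derivative of $\gamma$ at $e$ equals $\lambda$. So the stable manifold of a smooth extension of $\gamma$ is transverse to $\partial\Omega$, and it contains a point $x\in\Omega$. By (i) again, $\gamma^k\to e$ on $\Omega$, and hence $D\gamma^k(x)\to0$.

The matrices $A_k=D\gamma(\gamma^kx)$ differ from $D\gamma(e)$ by $O(\theta^k)$, for some $\theta<1$. Let $\mu$ be an eigenvalue of $D\gamma(e)$ of largest modulus, with left eigenvector $\ell$. For large $m$ we have $\|A_{k-1}\cdots A_m\|\le C(|\mu|\theta^{-1/2})^{k-m}$. Summing increments, we see that $\mu^{m-k}\ell A_{k-1}\cdots A_m$ stays within $O(\theta^m)$ of $\ell$. Since the products tend to zero, $|\mu|<1$. \epf

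\begin{lemma}\label{model}
The domain $\Omega$ is biholomorphic to $M=\{\re w>P(z)\}$. Here $P$ is a real polynomial without pluriharmonic terms, homogeneous of weight $1$ for some weights $0<a_i\le1/2$ of the $z_i$. The biholomorphism takes $e$ to $0$, and it can be chosen to be a $C^m$ diffeomorphism up to the boundary near $e$, for any given $m$.
\end{lemma}

\pf Let $\lambda^{a_i}$ be the moduli of the eigenvalues of $D\gamma(e)$, and give the corresponding coordinates the weights $a_i>0$. For any $N$, the Poincar\'e--Dulac theorem (see \cite{RR}) gives a polynomial local change of coordinates $T$ and a weight-preserving polynomial automorphism $\Gamma$ such that
$$T\gamma=\Gamma T+O(|x|^N).$$
The maps $\Gamma^{-k}$ have bounded degree, and their coefficients are $O(C^k)$. Near $e$, the maps $\gamma^k$ tend to $e$ exponentially in $C^m$. So for large $N$ the limit $\Phi=\lim\Gamma^{-k}T\gamma^k$ exists in $C^m$ near $e$ in $\overline\Omega$. It is a local diffeomorphism with $\Phi\gamma=\Gamma\Phi$. This equation extends $\Phi$ to an injective holomorphic map on all of $\Omega$. We take $m$ large.

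The function $\rho\circ\gamma/(\lambda\rho)$ is smooth and positive, and it equals $1$ at $e$. Hence $\lim\lambda^{-k}\rho\circ\gamma^k$ exists and is a smooth defining function near $e$. In the coordinates $\Phi$ it becomes a function $U$ with $U\circ\Gamma=\lambda U$.

On polynomials of weight $b$, all eigenvalues of $\Gamma^*$ have modulus $\lambda^b$. So the Taylor polynomial of $U$ has no terms of weight less than $1$. The difference $E$ between $U$ and its part of weight $1$ satisfies $E=\lambda^{-k}E\circ\Gamma^k\to0$. Thus $U$ is a homogeneous polynomial of weight $1$, with $dU(0)\ne0$.

After a weight-preserving change of coordinates, $U=\re w-P(z)$, where $w$ has weight $1$ and $P$ has no pluriharmonic terms. The sets $\Phi(\Omega)$ and $M$ are $\Gamma$-invariant and agree near $0$, so they are equal. If some $a_i$ exceeded $1/2$, then $P$ would vanish on the $z_i$-axis, and $M$ would contain a complex line. \epf

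The theorem announced in the Introduction now follows.

\begin{theorem}
Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with $C^\infty$ boundary and noncompact automorphism group. Then $\Omega$ is biholomorphic to a polynomial ellipsoid, by a map that extends to a diffeomorphism of the closures. In particular, every boundary point of $\Omega$ is of finite type in the sense of D'Angelo.
\end{theorem}

\pf Carry the field $Y$ of Lemma \ref{contr} over to $M$, and take the part of weight $1$ of its Taylor expansion at $0$. By Theorem \ref{parab}(ii), and because $a_i<1$, this part is a nonzero real multiple of
$$Y_1=(w^2+\alpha w+\beta)\partial_w+wE+B .$$
Here $\alpha$ and $\beta$ are holomorphic polynomials in $z$, and $E$ and $B$ are holomorphic polynomial fields in $z$, of weights $0$ and $1$. All four vanish at $z=0$.

The function $Y_1(\re w-P)$ is real when $w=P+it$. Comparing powers of $t$, we get
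$$2P+\re\alpha=2\re EP,\qquad P\im\alpha+\im\beta=2P\im EP+2\im BP .$$
The polynomials $P$, $EP$ and $BP$ have no pluriharmonic terms. So $\alpha=\beta=0$. With $S=\im EP$, we are left with
\begin{equation}\label{alg}
iS=P-\bar EP,\qquad (B-\bar B)P=-2iPS .
\end{equation}

We claim that $S=0$. Let $\mathcal N$ be the algebra of polynomials in $z,\bar z$ that are killed by some power of $B$. It is stable under $\bar E$. Let $P_b$, for $0<b<1$, be the part of $P$ of weight $b$ in $\bar z$. Every term of $\bar BP$ has weight greater than $1$ in $\bar z$. Hence (\ref{alg}) gives
$$BP_b=-2\sum_{b'+b''=b}P_{b'}\big(P_{b''}-\bar EP_{b''}\big).$$
By induction on $b$, both $P$ and $S$ lie in $\mathcal N$. Being real, they are also killed by a power of $\bar B$, and hence by a power of $B-\bar B$.

For a nonzero polynomial killed by a power of this derivation, define its degree to be the largest power that does not kill it. Degrees add under multiplication. If $S\ne0$, the two sides of the second equation in (\ref{alg}) would have different degrees. So $S=0$, that is, $EP=\bar EP=P$.

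The field $E$ preserves the finite-dimensional spaces of homogeneous holomorphic polynomials. So its flow exists for all complex times, and $P(e^{sE}z)=e^{2\re s}P(z)$. Suppose that $P(z)\le0$ for some $z\ne0$. The entire curve $(e^{sE}z,1)$ lies in $M$, so it is constant and $E(z)=0$. Then $P=EP$ vanishes on the nonconstant entire curve $(e^{a_is}z_i)_i$. This again gives an entire curve in $M$, which is impossible. Thus $P>0$ away from $0$, and the set $\{P<1\}$ is bounded.

The flow of $iE$ preserves this bounded set. So $E$ is diagonalizable, with real eigenvalues, on each space of homogeneous holomorphic polynomials. Choose eigenfunctions of weights $a_i$ with independent linear parts as new coordinates; this is a polynomial automorphism. Then $E=\sum\epsilon_iz_i\partial_{z_i}$, and every monomial $z^J\bar z^K$ of $P$ satisfies
$$\sum\epsilon_iJ_i=\sum\epsilon_iK_i=1.$$
Since $P$ is positive on each axis, $\epsilon_i=1/m_i$ for a positive integer $m_i$. The substitution
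$$w=\frac{1+w'}{1-w'},\qquad z_i=\frac{z_i'}{(1-w')^{1/m_i}}$$
identifies $M$ with the polynomial ellipsoid $\{|w'|^2+P(z')<1\}$.

This ellipsoid is bounded and pseudoconvex, and its boundary is smooth and real-analytic. It is therefore of finite type \cite{DF78}, and it satisfies Condition R \cite{Kohn79}. By Bell's theorem \cite{Bell}, a biholomorphism between two smoothly bounded pseudoconvex domains, one of which satisfies Condition R, extends to a diffeomorphism of the closures. Such an extension preserves the type of each boundary point. \epf

\end{document}
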